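\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\PPAD}{\ensuremath{\mathtt{PPAD}}}
\newcommand{\EOL}{\textsc{EndOfTheLine}}
\newcommand{\mone}{\ensuremath{\mathrm{Merlin}_1}}
\newcommand{\mtwo}{\ensuremath{\mathrm{Merlin}_2}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\xbf}{\mathbf{x}}
\newcommand{\ybf}{\mathbf{y}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\start}{\mathsf{start}}
\newcommand{\safe}{\mathsf{safe}}

\title{An Explicit Inapproximability Bound for\\ Two-Player Nash Equilibria}
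\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the task of finding any $\eps$-approximate Nash equilibrium
($\eps$-NE) of an $n\times n$ bimatrix game with payoffs in $[0,1]$.
Rubinstein showed that, under the exponential time hypothesis for \PPAD, this
takes $n^{\log^{1-o(1)}n}$ time for some tiny, unspecified $\eps>0$. Bounds for
substantial values of $\eps$ have been known only when the equilibrium must
meet an extra requirement, such as high social welfare. We prove that
Rubinstein's bound holds for $\eps=\frac1{100}$, under the same hypothesis and
with no extra requirement. The proof is an unconditional reduction that turns
an \EOL{} instance of size $m$ into a game of size $2^{O(m^{1/2+\gamma})}$, for
any fixed $\gamma>0$. It goes through a free game, and uses neither a Brouwer
function nor a PCP theorem for \PPAD.
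\end{abstract}

\section{Introduction}
\label{sec:intro}

Every bimatrix game has a Nash equilibrium, but computing one is
\PPAD-complete~\cite{DGP09,CDT09}. A central question in algorithmic game
theory is how close to an equilibrium an efficient algorithm can get. This
paper gives a numerical lower bound for that question.

\paragraph{Approximate equilibria.}
Suppose that all payoffs lie in $[0,1]$. A strategy profile is an
\emph{$\eps$-approximate Nash equilibrium} ($\eps$-NE) if no player can gain
more than $\eps$ by deviating. Up to arbitrarily small additive constants,
polynomial-time algorithms have reached $\eps=0.3393$~\cite{TS08}, then
$\eps=\frac13$~\cite{DFM23}, and recently $\eps\approx0.30954$~\cite{LL26}.
For each fixed $\eps>0$, the algorithm of Lipton, Markakis, and
Mehta~\cite{LMM03} runs in $n^{O(\log n)}$ time.

Rubinstein~\cite{R16} proved that this running time is essentially optimal for
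\emph{some} $\eps^*>0$, assuming the exponential time hypothesis for \PPAD{}
(PETH). His $\eps^*$ lies below a long chain of constants, each of which is
chosen to be much smaller than the next. A second route is the reduction of
Babichenko, Papadimitriou, and Rubinstein~\cite{BPR16} from the PCP conjecture
for \PPAD, a proof of which has recently been announced~\cite{OAIPCP}. This
also gives an existential constant. As far as we know, no numerical value has
been established for $\eps^*$. So it has remained open whether hardness sets in
at any accuracy that one would actually ask for. For example, could an
equilibrium that is accurate to one percent be found in polynomial time?

\paragraph{Constrained approximate equilibria.}
More is known if the equilibrium must have nearly optimal social welfare. The
first lower bounds for this problem~\cite{HK11,BKW15} again concerned small
constants. Deligkas, Fearnley, and Savani~\cite{DFS16} gave a reduction from
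3SAT that works for every $\eps<\frac18$. We call it the DFS reduction. Their
idea is to simulate a \emph{free game} whose question sets have logarithmic
size. A player can then afford one strategy for each set of questions, and can
use these, in the manner of Feder, Nazerzadeh, and Saberi~\cite{FNS07}, to
punish an opponent who does not randomize. Since the punishment needs only
moderate payoffs, a large $\eps$ survives rescaling. The welfare requirement is
essential to their proof, because it excludes the equilibria in which both
players give meaningless answers.

\paragraph{Our results.}
We carry this idea over to the unconstrained problem. Assuming PETH, we show
that finding a $\frac1{100}$-NE of an $n\times n$ bimatrix game requires
$n^{\log^{1-o(1)}n}$ time (Theorem~\ref{thm:lower}). Thus the algorithm
of~\cite{LMM03} is essentially optimal already at an accuracy of one percent.

Behind this is an unconditional reduction (Theorem~\ref{thm:main}). For each
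$\gamma>0$, it maps an \EOL{} instance of size $m$ to a game of size
$2^{O(m^{1/2+\gamma})}$, in which every $\frac1{100}$-NE reveals a solution. So
to rule out polynomial time, it is enough to assume that \EOL{} needs
$2^{m^{1/2+c}}$ time for some $c>0$.

Our hypothesis and running time bound are the same as in~\cite{R16}, and the
improvement is in $\eps$. We do not determine the exact threshold for
polynomial time. Under PETH, it now lies between $0.01$ and about $0.31$.

\paragraph{Techniques.}
The reduction has three parts. They are arranged so that all of the
uncontrolled constants affect the size of the game, rather than $\eps$.

In Section~\ref{sec:free} we build a free game in which the two provers claim
to hold equal or adjacent vertices of an \EOL{} graph. As in~\cite{R16}, we
refine the graph so that each edge changes at most one bit, and we encode
vertices by a linear code together with a proof of validity. What we add is a
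\emph{list decoding} guarantee. Almost all of the acceptance probability is
explained by a constant number of genuine vertices, and this holds for all
question distributions of bounded density, even those far from uniform.

In Section~\ref{sec:path} we study a \emph{path game}, which is played directly
on the vertices. It takes the place of the welfare requirement, and of the
Brouwer function in~\cite{R16}. We prove that the two regrets sum to at least
$0.0211$ unless an end of a line is played. The design follows the picture
behind the construction of Hirsch, Papadimitriou, and Vavasis~\cite{HPV89},
which has a forward flow along each line, a backward flow around it, and a
default flow towards the start.

In Section~\ref{sec:hard} we combine the two, following the DFS reduction.
Since we only need bounded density, the sets used for punishment can be very
small. An opponent who randomizes well is then almost never punished, and we
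can give $95\%$ of the payoff range to the path game.

\paragraph{Other related work.}
For polymatrix and graphical games, existential constants were replaced by
explicit ones through the \textsc{Pure-Circuit} problem~\cite{DFHM24}. Deng,
Li, Wang, and Zhang~\cite{DLWZ26} amplify Rubinstein's bound to every $\eps<1$,
by increasing the number of players to a constant that depends on $\eps$ and
$\eps^*$. Golowich~\cite{G26} gives conditionally tight bounds for two players
when $\eps$ tends to zero. Free games were first used for quasi-polynomial
lower bounds by Aaronson, Impagliazzo, and Moshkovitz~\cite{AIM14}, and
subset-guessing games go back to Alth\"ofer~\cite{A94}.

\section{Preliminaries}
\label{sec:pre}

We write $[n]=\{1,\dots,n\}$ and $(a)_+=\max(a,0)$. A bimatrix game is a pair
$(R,C)$ of payoff matrices, for the row player and the column player, with
entries in $[0,1]$. Duplicating strategies makes a game square without
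affecting our results.

\paragraph{Approximate equilibria.}
Under a mixed strategy profile $(\xbf,\ybf)$, the \emph{regret} of the row
player is $\max_i(R\ybf)_i-\xbf^TR\ybf$, and that of the column player is
$\max_j(\xbf^TC)_j-\xbf^TC\ybf$. The profile is an $\eps$-NE if both regrets
are at most $\eps$. An $\eps$-well-supported equilibrium is in particular an
$\eps$-NE, so our lower bound covers that notion too.

\paragraph{End of the line.}
We reduce from the following problem. The size $m$ of an instance is the total
number of inputs and gates, where gates have fan-in at most two.

\begin{tcolorbox}[title=\EOL]
Input: Circuits $\cS,\cP:\{0,1\}^\ell\to\{0,1\}^\ell$ with
$\cP(0)=0\ne\cS(0)$.

\smallskip
Output: A string $u$ with $\cP(\cS(u))\ne u$, or a string $u\ne0$ with
$\cS(\cP(u))\ne u$.
\end{tcolorbox}

PETH states that \EOL{} requires $2^{\widetilde\Omega(m)}$
time~\cite{BPR16,R16}. We only use the consequence that there is no
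$2^{O(m^{1-c})}$ time algorithm for any $c>0$.\footnote{The recently announced
subexponential algorithms for 3SAT~\cite{OAIETH,Cl26} save polylogarithmic
factors in the exponent. As observed in~\cite{DLWZ26}, they do not contradict
PETH.}

We work with directed graphs in which all in-degrees and out-degrees are at
most one. We write $v^+$ and $v^-$ for the successor and predecessor of $v$. A
\emph{sink} has no successor, and a \emph{source} has no predecessor.

\paragraph{Free games.}
In a free game, a referee called Arthur sends independent uniform questions to
two provers, \mone{} and \mtwo. Each returns an answer without seeing the other
question, and Arthur accepts or rejects. We call a question together with an
answer a \emph{message}. In our simulation the provers choose their own
questions, so we need the following notion. If there are $N$ questions, then a
measure on messages is \emph{$K$-spread} if its total mass is at most $1$ and
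each question has mass at most $K/N$.

\paragraph{Two tools.}
The only external result that we use is the bivariate testing theorem of
Polishchuk and Spielman, in the following special case.

\begin{theorem}[\cite{PS94}]
\label{thm:ps}
Let $X$ and $Y$ be subsets of a field with $|X|=|Y|\ge4D$. Let $a_x$
$(x\in X)$ and $b_y$ $(y\in Y)$ be univariate polynomials of degree at most
$D$, such that $a_x(y)\ne b_y(x)$ for less than $\frac1{100}$ of the pairs in
$X\times Y$. Then there is a polynomial $Q$, of degree at most $D$ in each
variable, such that $Q(x,y)=a_x(y)=b_y(x)$ for at least $\frac{49}{50}$ of the
pairs.
\end{theorem}

We also need a standard form of the Johnson bound.

\begin{lemma}
\label{lem:johnson}
In a space of total mass at most $1$, a family of sets of mass at least
$\alpha\in(0,1]$, whose pairwise intersections have mass at most $\alpha^2/4$,
has at most $2/\alpha$ members.
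\end{lemma}
\begin{proof}
Otherwise, the union of $l=\lfloor2/\alpha\rfloor+1$ members would have mass at
least $l\alpha-\binom l2\alpha^2/4\ge\frac34l\alpha>1$.
\end{proof}

\section{Encoding a line as a free game}
\label{sec:free}

Fix an \EOL{} instance of size $m$. We may assume that $m$ exceeds any given
constant, since smaller instances can be solved by brute force. The
construction in this section depends on an integer $k\ge1$ and a small
$\delta>0$, both of which are constants.

\subsection{A local graph}

We first break each edge into steps that change at most one bit. The lemma is a
version of Rubinstein's \textsc{LocalEndOfALine}~\cite{R16}, and its proof uses
Bennett's method of computing and uncomputing~\cite{B73}.

\begin{lemma}
\label{lem:local}
In polynomial time we can construct $O(m)$ Boolean variables, a period $M$ with
$m\le M=O(m)$, and, for each time $\tau\in\mathbb Z_M$, a set of constraints
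$\Sigma_\tau$ and a \emph{pivot} variable, with the following properties.
\begin{itemize}
\item The scopes of all constraints come from one family of sets of size at
most three, in which each variable occurs at least once and $O(1)$ times.
\item Let $G$ be the graph whose vertices are the pairs $(\tau,z)$ such that
$z$ satisfies $\Sigma_\tau$, with an edge from $(\tau,z)$ to $(\tau+1,z')$ if
$z$ and $z'$ agree outside the pivot of time $\tau$. Then all in-degrees and
out-degrees of $G$ are at most one.
\item $G$ has a known source $v_0$. Any sink, and any other source, yields a
solution of the \EOL{} instance.
\end{itemize}
\end{lemma}
\begin{proof}
By adding $O(m)$ identity gates, we ensure that all fan-outs are at most two,
and that the outputs are distinct gates that feed nothing. The variables are
two $\ell$-bit registers $u$ and $u'$, the gates of $\cS$ with input $u$, the
gates of $\cP$ with input $u'$, and a dummy. Let $\cS_i$ and $\cP_i$ be the
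variables of the output gates. In $\Sigma_0$, every variable outside $u$ is
constrained to be $0$. To \emph{switch on} a gate is to replace this constraint
by the equation of the gate, and to \emph{switch off} is the reverse. One
period consists of the following steps.
\begin{enumerate}
\item Switch on the gates of $\cS$ in topological order. For each $i$, replace
$u'_i=0$ by $u'_i=\cS_i$. Switch on the gates of $\cP$ in topological order.
\item In a single step, add all of the constraints $u_i=\cP_i$.
\item In a single step, remove all of the constraints $u'_i=\cS_i$.
\item Switch off the gates of $\cS$ in reverse order. For each $i$, replace
$u_i=\cP_i$ by $u_i=0$. Switch off the gates of $\cP$ in reverse order.
\item For each $i$, replace $u_i=0$ by $u_i=u'_i$, and then replace that
constraint by $u'_i=0$.
\end{enumerate}
This returns us to $\Sigma_0$, and the first property is clear.

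Each step in items 1, 4 and 5 takes a variable that occurs in exactly one
constraint, which determines it from the other variables, and replaces that
constraint by another one of the same kind. We make this variable the pivot.
The edges at such a step form a perfect matching.

In items 2 and 3 the pivot is the dummy, so edges do not change the assignment.
Item 2 creates no sources, and its sinks have $u'=\cS(u)$ and $\cP(u')\ne u$.
Item 3 creates no sinks, and it creates one source for each $u'$ with
$\cS(\cP(u'))\ne u'$. We let $v_0$ be the source with $u'=0$.
\end{proof}

Note that every cycle of $G$ has length at least $M$.

\subsection{Tables}

\paragraph{The layout.}
Next we arrange the variables in a square of side $O(\sqrt m)$, in the spirit
of the partition lemma used in~\cite{BPR16,DFS16}. Colour the variables with
$O(1)$ colours so that variables in a common scope get different colours, and
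cut the colour classes into $O(\sqrt m)$ groups of size $O(\sqrt m)$. Say that
two scopes conflict if they meet a common group. Each scope has $O(\sqrt m)$
conflicts, so we can greedily give the scopes $O(\sqrt m)$ labels such that
conflicting scopes get different labels.

For each occurrence of a variable in a scope, we put a copy of the variable in
the cell whose row is the group of the variable and whose column is the label
of the scope. No cell is used twice, all copies of a variable lie in one row,
and each scope lies in one column.

\paragraph{The code.}
Let $d$ be the least integer such that $d^k$ is at least the side of the
square, and let $q$ be the least power of two with $q\ge4dk/\delta$. Define
\[
\Omega=\FF_q^k,\qquad N=|\Omega|=O(\sqrt m),\qquad \FF=\FF_{q^k}.
\]
Let $\ccal$ be the space of functions $\Omega\to\FF$ given by polynomials over
$\FF$ of degree less than $d$ in each variable. Define $\ccal^+$ in the same
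way, with $4d$ in place of $d$.

As in~\cite{PW04}, we also view these functions as univariate polynomials.
Identify $\Omega$ with $\FF$ as a vector space over $\FF_q$. Each coordinate is
then a map $s\mapsto\mathrm{Tr}(as)$, which has degree $q^{k-1}$. So every
member of $\ccal^+$ is a univariate polynomial of degree at most
$4dkq^{k-1}\le\delta N$. In particular, \emph{two distinct members of $\ccal^+$
agree in at most $\delta N$ points}. We use this fact throughout.

A \emph{table} is a function $Z:\Omega\times\Omega\to\FF$ whose rows
$Z(s,\cdot)$ and columns $Z(\cdot,t)$ all lie in $\ccal$. Let
$I\subseteq\Omega$ be a product of $k$ sets of size $d$, and let
$L_i\in\ccal$, for $i\in I$, be its Lagrange basis. Every function on
$I\times I$ extends to exactly one table. We place our square inside
$I\times I$. The table of an assignment $z$ has the value of each variable in
all of its cells, and $0$ in the unused cells of $I\times I$. Since $\FF$ has
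characteristic two, flipping the pivot of time $\tau$ adds a fixed table
$\Delta_\tau$.

\paragraph{Checking validity.}
For each cell $(i,j)\in I\times I$, we define two polynomials of degree at most
three, whose variables $(\lambda_l)$ are indexed by $I$.
\begin{itemize}
\item The \emph{row check} $a_{ij}$ is $\lambda_j$ if the cell is unused. It is
$\lambda_j^2-\lambda_j$ if the cell holds the first copy of a variable. It is
$\lambda_j-\lambda_{j'}$ if the cell holds a later copy, and the first copy is
in $(i,j')$.
\item For one chosen cell of each scope, the \emph{column check} $a^\tau_{ij}$
is the multilinear polynomial in the cells of that scope that is $0$ if the
constraints of $\Sigma_\tau$ with this scope hold, and $1$ otherwise. For all
other cells it is zero.
\end{itemize}
Thus $Z$ is the table of a vertex of time $\tau$ if and only if
$a_{ij}(Z(i,\cdot))=0$ and $a^\tau_{ij}(Z(\cdot,j))=0$ for all $i,j\in I$.
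Adding a table $\Delta_{\tau}$ does not affect whether the row checks hold.
Define
\begin{align*}
A[Z](s,t)&=\sum_{i,j\in I}L_i(s)L_j(t)\,a_{ij}(Z(s,\cdot)),\\
A_\tau[Z](s,t)&=\sum_{i,j\in I}L_i(s)L_j(t)\,a^\tau_{ij}(Z(\cdot,t)).
\end{align*}
The function $A_\tau[Z](s,\cdot)$ lies in $\ccal^+$, and its value at $t$ can
be computed from $s$, $t$ and $Z(\cdot,t)$. For $j\in I$, its value at $j$ is
$\sum_iL_i(s)\,a^\tau_{ij}(Z(\cdot,j))$, which is a member of $\ccal$ as a
function of $s$. The symmetric statements hold for $A[Z](\cdot,t)$. This gives
the following.

\begin{lemma}
\label{lem:checks}
If $Z$ passes all column checks of time $\tau$, then $A_\tau[Z](s,\cdot)$
vanishes on $I$ for every $s$. Otherwise, it does so for at most $\delta N$
values of $s$. Likewise, $A[Z](\cdot,t)$ vanishes on $I$ for every $t$ if $Z$
passes all row checks, and for at most $\delta N$ values of $t$ otherwise.
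\end{lemma}

\subsection{An agreement test}

The provers must convince Arthur that they hold the same table. The obvious
test compares a row with a column. For low agreement, that test was analysed
in~\cite{CMS17}, but over fields that are too large for us. We therefore ask
\mone{} for slightly more than one row.

For $s\in\Omega$ and $i\in[k]$, let $\ell_i(s)$ be the line of $q$ points that
agree with $s$ outside coordinate $i$. A \emph{star} at $s$ is the restriction
$\rho$ of some table to the rows in $\ell_1(s)\cup\dots\cup\ell_k(s)$. A
\emph{column} at $t$ is a function $\kappa\in\ccal$. We regard $s$ as part of
the star, and $t$ as part of the column. The two \emph{match} if
$\rho(s',t)=\kappa(s')$ for every row $s'$ of the star.

\begin{lemma}
\label{lem:agree}
For every $k$ and $\alpha\in(0,1)$ there is a $\beta>0$ such that the following
holds for all sufficiently small $\delta$. Suppose that we are given a star
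$\rho_s$ at each $s$ in some subset of $\Omega$, and a column $\kappa_t$ at each
$t\in\Omega$, and that at least $\alpha N^2$ pairs match. Then at least
$\beta N$ of the given stars belong to one table.
\end{lemma}
\begin{proof}
The idea is that stars with a line in common match almost the same columns. By
walking along lines, we find a large rectangle on which agreement is almost
perfect. Let
\[
\theta=\frac{\alpha^2}{32k},\qquad \beta=\theta^k,\qquad
\xi=\frac{\beta}{200k},\qquad
\delta\le\min\Big\{\frac{\alpha^2}{16},\ \xi\theta,\ \frac\beta4\Big\}.
\]
Let $S_0$ be the set of points whose star matches at least $\alpha N/2$ of the
columns. Then $|S_0|\ge\alpha N/2$. For $s\in S_0$, define
\[
T(s)=\{t:\rho_s(s,t)=\kappa_t(s)\},\qquad
T_i(s)=\{t:\rho_s(s',t)=\kappa_t(s')\text{ for all }s'\in\ell_i(s)\}.
\]
We have $T_i(s)\subseteq T(s)$ and $|T_i(s)|\ge\alpha N/2$.

\emph{Classes.} Put two points of $S_0$ in the same \emph{$i$-class} if they
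lie on a common line in direction $i$, and their stars coincide on the rows of
that line. The set $T_i(s)$ depends only on the $i$-class of $s$. Two different
classes on one line disagree on some row, so their sets $T_i$ share at most
$\delta N$ elements. By Lemma~\ref{lem:johnson}, each line has at most
$4/\alpha$ classes. So there are at most $4kN/(\alpha q)$ classes over all
directions.

\emph{Pruning.} Fix an $i$-class and a point $t$ outside its set $T_i$. On the
line of the class, $\kappa_t$ and $\rho_s(\cdot,t)$ are distinct polynomials of
degree less than $d$, so $t\in T(s)$ for fewer than $d$ members $s$. Hence at
most $d/\xi$ members have $|T(s)\setminus T_i(s)|>\xi N$. For every class,
delete these members from $S_0$. Then, as long as some class has a positive
number of remaining members that is below $\theta q$, delete them too. The
number of deleted points is at most
\[
\frac{4kN}{\alpha q}\Big(\frac d\xi+\theta q\Big)
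\le\frac{8k\theta N}{\alpha}=\frac{\alpha N}4,
\]
so some point $s_0$ remains.

\emph{Walking.} Starting from $s_0$, for $i=1,\dots,k$ in turn, move to any
remaining member of the current $i$-class. Different walks have different
endpoints, so there are at least $(\theta q)^k=\beta N$ endpoints. For a step
from $s$ to $s'$ in direction $i$, we have $T_i(s)=T_i(s')\subseteq T(s')$, and
so $|T(s)\setminus T(s')|\le\xi N$. Therefore every endpoint $s$ satisfies, for
all $i$,
\[
|T(s_0)\setminus T(s)|\le k\xi N=\frac{\beta N}{200},\qquad
|T(s_0)\setminus T_i(s)|\le(k+1)\xi N\le\frac{\beta N}{100}.
\]

\emph{Interpolating.} Let $X$ be a set of $N'=\lceil\beta N\rceil$ endpoints,
and let $Y\subseteq T(s_0)$ have the same size. Theorem~\ref{thm:ps} applies to
the polynomials $\rho_s(s,\cdot)$ and $\kappa_t$, with
$D=\lfloor\delta N\rfloor$, and gives a polynomial $Q$. By Markov's inequality,
for at least $0.96N'$ points $s\in X$, the polynomials $Q(s,\cdot)$ and
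$\rho_s(s,\cdot)$ agree on half of $Y$, and so are equal. Every row of $Q$ is a
linear combination of any $D+1$ of these rows, so every row of $Q$ lies in
$\ccal$. In the same way, $Q(\cdot,t)=\kappa_t$ for all $t$ in a set
$Y'\subseteq Y$ of size at least $0.96N'$, and every column of $Q$ lies in
$\ccal$. Thus $Q$ is a table.

Finally, let $s\in X$ and $s'\in\ell_i(s)$. For each $t\in Y'\cap T_i(s)$ we
have $\rho_s(s',t)=\kappa_t(s')=Q(s',t)$. There are at least $0.95N'>D$ such
points, so $\rho_s(s',\cdot)=Q(s',\cdot)$. Hence $\rho_s$ is a star of $Q$ for
every $s\in X$.
\end{proof}

We now pass from one table to a short list that explains nearly all matches.

\begin{lemma}
\label{lem:list}
For every $k$, $K\ge1$ and $\zeta\in(0,1)$ there is a $\Lambda_0$ such that the
following holds for all sufficiently small $\delta$. Given $K$-spread measures
$\mu$ on stars and $\nu$ on columns, we can compute a list of at most
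$\Lambda_0$ tables, such that the pairs that match but do not belong to a
common listed table have $(\mu\times\nu)$-mass at most $3\zeta$. The running
time is polynomial in $2^N$ and the length of the input.
\end{lemma}
\begin{proof}
Call a star \emph{popular} if the columns that it matches have $\nu$-mass at
least $\zeta$. Matches that involve other stars have mass at most $\zeta$. The
columns that match two given distinct stars at the same point have mass at most
$K\delta\le\zeta^2/4$. So by Lemma~\ref{lem:johnson}, there are at most
$2N/\zeta$ popular stars.

Take $\beta$ from Lemma~\ref{lem:agree} with $\alpha=\zeta/K^2$. Call a star
\emph{covered} if it belongs to a listed table. Starting from the empty list,
we repeatedly add a table that has at least $\beta N$ uncovered popular stars.
Such a table can be found, if it exists, by solving one linear system for each
set of popular stars. The process stops after at most
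$\Lambda_0=2/(\zeta\beta)$ rounds.

Suppose that the matches that involve uncovered popular stars still have mass
more than $\zeta$. At each $s$ that has such a star, choose the one that
matches the largest $\nu$-mass. Then at each $t$, choose the column that
matches the most chosen stars. Since both measures are $K$-spread, more than
$\zeta N^2/K^2$ chosen pairs match. By Lemma~\ref{lem:agree}, the process would
not have stopped.

It remains to count matches between a star of a listed table $Z$ and a column
that does not belong to $Z$. Such a column agrees with $Z$ in at most
$\delta N$ points $s$. So these matches have mass at most
$\Lambda_0K\delta\le\zeta$.
\end{proof}

\subsection{A free game}

A \emph{move} from time $\tau$ is one of the five pairs
\[
(\tau,0),\quad(\tau+1,0),\quad(\tau+1,\Delta_\tau),\quad
(\tau-1,0),\quad(\tau-1,\Delta_{\tau-1}).
\]
Two vertices, with times $\tau,\tau'$ and tables $Z,Z+\Delta$, are equal or
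adjacent exactly when $(\tau',\Delta)$ is a move from $\tau$.

To certify validity, each prover supplies polynomials that can be spot-checked
against the answer of the other prover. This is the sum-check
idea~\cite{LFKN92}, in the form used by Aaronson and Wigderson~\cite{AW09}.

\begin{definition}
In the free game $\fcal$, both question sets are $\Omega$.
\begin{itemize}
\item On question $s$, \mone{} returns a time $\tau$, a star $\rho$ at $s$, and
a \emph{hint} $\varphi_{\tau',\Delta}\in\ccal^+$ for each of the five moves
$(\tau',\Delta)$ from $\tau$. His message is \emph{honest} for $(\tau,Z)$ if
$\rho$ belongs to $Z$, and
$\varphi_{\tau',\Delta}=A_{\tau'}[Z+\Delta](s,\cdot)$ for all five moves.
\item On question $t$, \mtwo{} returns a time $\tau'$, a column $\kappa$ at
$t$, and a hint $\varphi\in\ccal^+$. His message is honest for $(\tau',Z')$ if
$\kappa=Z'(\cdot,t)$ and $\varphi=A[Z'](\cdot,t)$.
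\end{itemize}
Arthur accepts if there is a $\Delta$ such that $(\tau',\Delta)$ is a move from
$\tau$, and the following conditions hold.
\begin{enumerate}
\item The star $\rho$ matches the column $\kappa+\Delta(\cdot,t)$.
\item All five hints of \mone{} have the values at $t$ that honest hints have
when $Z(\cdot,t)=\kappa+\Delta(\cdot,t)$. The hint of \mtwo{} has the value at
$s$ that an honest hint has when $Z'(s,\cdot)=\rho(s,\cdot)+\Delta(s,\cdot)$.
\item The hints $\varphi_{\tau,0}$, $\varphi_{\tau',\Delta}$ and $\varphi$
vanish on $I$.
\end{enumerate}
\end{definition}

Each prover has $2^{O(qN\log N)}$ messages. A message is honest for a vertex of
$G$ if it is honest for the time and the table of that vertex. By
Lemma~\ref{lem:checks}, we have the following completeness property.

\begin{lemma}
\label{lem:honest}
Arthur accepts every pair of messages that are honest for equal or adjacent
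vertices.
\end{lemma}

Given an ordered list $\lcal$ of vertices, we \emph{decode} a message to the
first vertex of $\lcal$ for which it is honest, and to the symbol $*$ if there
is none. A pair of messages is \emph{unexplained} if Arthur accepts it, but it
does not decode to a pair of equal or adjacent vertices.

\begin{lemma}
\label{lem:decode}
For every $k$, $K\ge1$ and $\eta\in(0,1)$ there are constants $\delta$ and
$\Lambda$ with the following property. Given $K$-spread measures $\mu$ and
$\nu$ on the messages of the two provers, we can compute a list $\lcal$ of at
most $\Lambda$ vertices, beginning with $v_0$, for which the unexplained pairs
have $(\mu\times\nu)$-mass at most $\eta$. The running time is polynomial in
$2^N$ and the length of the input.
\end{lemma}
\begin{proof}
Call a time \emph{frequent} if it has $\nu$-mass at least $\eta/9$. Accepted
pairs have $\tau'\in\{\tau-1,\tau,\tau+1\}$, so those in which $\tau'$ is not
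frequent have mass at most $\eta/3$.

There are at most $45/\eta$ triples $(\tau,\tau',\Delta)$ in which $\tau'$ is
frequent and $(\tau',\Delta)$ is a move from $\tau$. For each triple, apply
Lemma~\ref{lem:list}, with $\zeta=\eta^2/405$, to the stars that $\mu$ sends
with time $\tau$ and the columns that $\nu$ sends with time $\tau'$, after
adding $\Delta$ to the columns. For each resulting table $Z$, if both
$(\tau,Z)$ and $(\tau',Z+\Delta)$ describe vertices, then add these vertices to
$\lcal$. Including $v_0$, the list has at most $\Lambda=1+90\Lambda_0/\eta$
members. This bound does not depend on $\delta$.

After discarding further mass $(45/\eta)\cdot3\zeta=\eta/3$, every accepted
pair is accepted through one of the triples, with a star that belongs to a
table $Z$ listed for that triple, and a column that belongs to $Z+\Delta$. Fix
the triple and $Z$. We discard three more sets of such pairs, each of mass at
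most $K\delta$.
\begin{itemize}
\item The message of \mone{} is not honest for $(\tau,Z)$. Then one of his
hints is wrong, so condition 2 holds for at most $\delta N$ questions $t$.
\item The message of \mtwo{} is not honest for $(\tau',Z+\Delta)$. This case is
symmetric.
\item Both are honest, but $(\tau,Z)$ or $(\tau',Z+\Delta)$ does not describe a
vertex. Then $Z+\Delta$ fails a row check, or one of the two tables fails a
column check of its time. By Lemma~\ref{lem:checks}, condition 3 confines $t$
or $s$ to a fixed set of size at most $\delta N$.
\end{itemize}
All remaining accepted pairs are honest for equal or adjacent vertices of
$\lcal$. Such a pair is explained unless one of its messages is honest for two
vertices of $\lcal$. Distinct tables share at most $\delta N$ rows and at most
$\delta N$ columns, so these pairs have mass at most $\Lambda^2K\delta$. We
choose $\delta$ small enough that $(3\Lambda+\Lambda^2)K\delta\le\eta/3$.
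\end{proof}

\section{The path game}
\label{sec:path}

\paragraph{Overview.}
We now define an exponentially large game $\pcal$ on the vertex set $V$ of $G$.
The column player picks a vertex, or opts out. The row player tries to guess
that vertex, and also picks a direction. The column player does best by being
one step beyond the guess in that direction.

The backward direction is rewarded when the column player opts out. So if
opting out is rare, then the row player points forwards, and there is regret at
the rear of the support. If it is common, then the row player points backwards,
and there is regret at the front. In between, the two directions can cancel.
But then either play is concentrated near one vertex, and opting out is a
mistake, or play is scattered, and staying in is a mistake.

\subsection{The construction}

The columns of $\pcal$ are the vertices $v\in V$, the column $\out$, and the
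column $*$. The rows are $F_v$ and $B_v$ for $v\in V\cup\{*\}$, and two further
rows $\start$ and $\safe$. The symbol $*$ will stand for messages that cannot
be decoded. Table~\ref{tab:path} gives the payoffs.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|c|c|}
\hline
Row & Special columns & $\out$ & Any other column\\
\hline\hline
$F_v$, $v\in V$ & $(1,\,0.75)$ at $v$, and $(0.6,\,1)$ at $v^+$
 & $(0,\,0.6)$ & $(0,\,0)$\\
$B_v$, $v\in V$ & $(0.8,\,0.75)$ at $v$, and $(0,\,1)$ at $v^-$
 & $(0.74,\,0.6)$ & $(0,\,0)$\\
$F_*$ & none & $(0,\,0.6)$ & $(0,\,0)$\\
$B_*$ & none & $(0.74,\,0.6)$ & $(0,\,0)$\\
$\start$ & $(0,\,1)$ at $v_0$ & $(1,\,0.6)$ & $(0,\,0)$\\
$\safe$ & none & $(0.32,\,0.6)$ & $(0.32,\,0)$\\
\hline
\end{tabular}
\caption{The path game $\pcal$. The payoff of the row player comes first. If
$v^+$ or $v^-$ does not exist, then the corresponding entry is absent.}
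\label{tab:path}
\end{table}

\begin{lemma}
\label{lem:path}
Let $(\xbf,\ybf)$ be a profile of $\pcal$. Suppose that the support of $\ybf$
contains no sink, no source other than $v_0$, and no entire cycle. Then the two
regrets sum to at least $0.0211$.
\end{lemma}

For the rest of this section we fix such a profile. Let $\Phi$ be the sum of
the regrets, and assume for contradiction that $\Phi<0.0211$.

\paragraph{Notation.}
Let $f$ and $g$ be the best response payoffs of the row and column player. Let
$e(\sigma)\ge0$ be the amount by which row $\sigma$ falls short of $f$, and let
$\pi(v)$ be the payoff of column $v$. We write $x(\sigma)$ and $y_v$ for the
probabilities, and take them to be zero for strategies that do not exist. Let
$r=y_{\out}$ and $w=1-r$. Define
\[
E=\sum_\sigma x(\sigma)e(\sigma),\qquad
L=\sum_{v\in V\cup\{*\}}y_v\,(g-\pi(v)),\qquad T=E+L.
\]
The column $\out$ always pays $0.6$, so $g\ge0.6$ and
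\begin{equation}
\label{eq:phi}
\Phi=T+r(g-0.6).
\end{equation}
In particular $L\le T<0.0211$. We describe the shape of $\ybf$ by
\[
p=\max_{v\in V}y_v,\qquad \psi=\max_{v\in V}(y_v+0.6y_{v^+}),\qquad
j=w-\max_{v\in V}(y_v+y_{v^+}).
\]
The rows $F_v$, $B_v$ and $\start$ show that
\begin{equation}
\label{eq:f}
f\ge\psi,\qquad f\ge0.74r+0.8p,\qquad f\ge r.
\end{equation}
Clearly $p\le\psi\le\min\{w-j,\,1.6p\}$. If $v$ attains the maximum in the
definition of $j$, then $\psi\ge y_v+0.6y_{v^+}$, $\psi\ge y_{v^+}$, and
$p\ge0.3y_v+0.7y_{v^+}$. Hence
\begin{equation}
\label{eq:shape}
p\ge\frac{w-j}2,\qquad \psi\ge\frac{w-j}{1.4},\qquad \psi+p\ge1.3(w-j).
\end{equation}

\subsection{Concentration}

We first show that the column player pays for any probability that is placed
outside $\out$ and the heaviest edge.

\begin{lemma}
\label{lem:col}
If $w\ge0.211$, then $L\ge(2g-1)j$.
\end{lemma}
\begin{proof}
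Let $c=2g-1\ge0.2$, and call $g-\pi(v)$ the deficit of $v$. No row gives the
column player a positive payoff at two distinct non-adjacent vertices. So the
deficits of two such vertices sum to at least $c$. The column $*$ has deficit
$g\ge c$. We claim that $L\ge c\min\{j,w/2\}$.

Let $v$ be a vertex with the least deficit $b$. If $b\ge c/2$, then
$L\ge cw/2$. Otherwise, subtract $b$ from every deficit. Each column other than
$\out$, $v^-$, $v$ and $v^+$ is left with at least $c-2b$. If $v^-$ and $v^+$
both exist, then they are distinct and non-adjacent, and so together they are
left with at least $c-2b$. Therefore
\[
L\ge bw+(c-2b)\big(w-y_v-\max\{y_{v^-},y_{v^+}\}\big)
\ge2b\cdot\frac w2+(c-2b)j,
\]
which proves the claim. Since $cw/2\ge0.0211>L$, the lemma follows.
\end{proof}

Next we show that the row player must also concentrate, which gives the column
player a best response payoff close to $0.75$.

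\begin{lemma}
\label{lem:row}
Let $c=\frac3{16}$ if $r\le0.15$, and let $c=0.106$ if $0.15<r\le\frac49$. In
both cases $T\ge c\,(1-\frac43g)$.
\end{lemma}
\begin{proof}
We may assume that $g\le0.75$. It is enough to prove that
\begin{equation}
\label{eq:row}
E\ge(c-j)\big(1-\tfrac43g\big),
\end{equation}
because $1-\frac43g\le0.2\le2g-1$, and so Lemma~\ref{lem:col} gives
$L\ge j(1-\frac43g)$. To prove~\eqref{eq:row}, we may assume that $c>j$.

Call the rows $F_v$ and $B_v$ with $v\in V$ \emph{placed}, and call their
special columns their \emph{ends}. Every other row has $e(\sigma)\ge c-j$.
Indeed, by~\eqref{eq:f} and~\eqref{eq:shape}, the rows $F_*$, $B_*$ and
$\start$, which earn at most $r$, have
\[
e(\sigma)\ge0.8p-0.26r\ge0.4-0.66r-j\ge c-j.
\]
If $r\le0.15$, then $e(\safe)\ge w/1.4-0.32-j\ge0.28-j$. Otherwise
$e(\safe)\ge0.74r+0.4w-0.32-j\ge0.13-j$.

Now let $\sigma$ and $\sigma'$ be placed rows with no common end. We claim that
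\begin{equation}
\label{eq:pair}
e(\sigma)+e(\sigma')\ge0.8(\psi+p-w).
\end{equation}
We have $e(F_v)\ge0.8(\psi-y_v-y_{v^+})$ and $e(B_v)\ge0.8(p-y_v)$. Since
$\psi\ge p$, this proves~\eqref{eq:pair} unless the rows are $B_v$ and
$B_{v'}$. In that case $v$ and $v'$ are distinct and non-adjacent, so one of
them has probability at most $j$. The sum is then at least $0.8(p-j)$, which
suffices because $\psi\le w-j$. By~\eqref{eq:shape}, and since $0.24w\ge1.04c$
in both cases, the right side of~\eqref{eq:pair} is at least
$0.24w-1.04j\ge c-j$.

Since $c>j$, any best response $\sigma^*$ is placed. Every row that shares no
end with $\sigma^*$ has $e(\sigma)\ge c-j$. If $\sigma^*$ has two ends, then
let $a$ and $a'$ be the probabilities of the rows that share only its first
end, and only its second end. A row of the first kind and a row of the second
kind have no common end, because $G$ has no short cycles. So these rows
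contribute at least $(c-j)\min\{a,a'\}$ to $E$.

It follows that $\sigma^*$ has an end $v$ such that $E\ge(c-j)(1-X)$, where $X$
is the probability of the placed rows that have $v$ as an end. Finally,
$g\ge\pi(v)\ge0.75X$, which gives~\eqref{eq:row}.
\end{proof}

\subsection{The two flows}

We now deal with small and large $r$. Both arguments compare the payoff of a
vertex with that of a neighbour, using the formula
\begin{equation}
\label{eq:pi}
\pi(v)=x(F_{v^-})+\tfrac34x(F_v)+\tfrac34x(B_v)+x(B_{v^+})
+\mathbf 1[v=v_0]\,x(\start).
\end{equation}
Let $x_F=\sum_{v\in V}x(F_v)$ and $x_B=\sum_{v\in V}x(B_v)$.

\begin{lemma}
\label{lem:forward}
If $r\le0.15$, then $5T\ge\frac17-0.89r$.
\end{lemma}
\begin{proof}
Let $h=\frac43(0.2\psi-0.74r)$. We first show that $T\ge gh/4$. We may assume
that $h>0$. Then $\psi>3.7r$ and $h\le\frac4{15}\psi<p$. For all $v\in V$,
\eqref{eq:f} gives
\begin{equation}
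\label{eq:fw}
e(F_v)\ge0.4\psi-y_v\ge h-y_v,\qquad e(B_v)\ge\tfrac34h,\qquad
e(\start)\ge\psi-r\ge h.
\end{equation}
For each $u\in[0,h)$, walk backwards from a fixed vertex of probability $p$,
and stop at the first vertex $v=v(u)$ with $y_{v^-}\le u$. The walk stops
because the support contains no cycle, and we have $y_{v^-}\le u<y_v$. Since
$v$ is in the support, it has a successor, and
$g\ge\pi(v^+)\ge x(F_v)+\frac34x(B_{v^+})$. Substituting this
into~\eqref{eq:pi} gives
\[
\pi(v)\le\tfrac34g+x(F_{v^-})+x(\start)+\tfrac34x(B_v)+\tfrac7{16}x(B_{v^+}),
\]
and hence
\[
g-\pi(v)\ge\tfrac14g-x(F_{v^-})-x(\start)-\tfrac34x_B.
\]
We integrate this over $u$. For each $v$, the set of $u$ with $v(u)=v$ has
measure at most $y_v$, and also at most $(h-y_{v^-})_+$. Therefore,
by~\eqref{eq:fw},
\[
L\ge\frac{gh}4-\sum_{v\in V}x(F_v)(h-y_v)_+-h\,x(\start)-\frac34h\,x_B
\ge\frac{gh}4-E.
\]

Lemma~\ref{lem:row} gives $g\ge0.75-4T>0.66$, and then Lemma~\ref{lem:col}
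gives $j\le T/0.32$. From $T\ge gh/4$ and~\eqref{eq:shape}, we get
\[
\frac T{0.22}\ge0.2\psi-0.74r\ge\frac{1-r-j}7-0.74r
\ge\frac17-0.89r-\frac T{2.24}.
\]
The lemma follows because $\frac1{0.22}+\frac1{2.24}<5$.
\end{proof}

The backward flow is similar, except that it can run into $v_0$. This is where
the row $\start$ is needed.

\begin{lemma}
\label{lem:backward}
We have $r<\frac49$.
\end{lemma}
\begin{proof}
Suppose that $r\ge\frac49$, and let $H=0.1408$. We claim that $f\ge0.74r+H$. If
$r\ge0.542$, then this follows from $f\ge r$. Otherwise $w>0.458$, and
Lemma~\ref{lem:col} gives $j\le5L<0.1055$. Then $0.8p\ge0.4(w-j)>H$, and the
claim follows from~\eqref{eq:f}.

Thus every row that earns at most $0.74r$ has $e(\sigma)\ge H$. This includes
$F_*$, $B_*$ and $\safe$, because $0.74r>0.32$. For $v\in V$, using
$0.8p\ge0.6y_v+0.2y_{v^+}$, we also have
\begin{equation}
\label{eq:bw}
e(B_v)\ge H-0.8y_v,\qquad e(F_v)\ge0.74r-0.4w>0.106>\tfrac34H.
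\end{equation}

Let $h=\min\{H,\ 0.8\max_{v\in V\setminus\{v_0\}}y_v\}$. For each $u\in[0,h)$,
walk forwards from a fixed vertex that attains this maximum, until we reach a
vertex $v$ with $0.8y_{v^+}\le u<0.8y_v$. This vertex is in the support and is
not $v_0$, so it has a predecessor, and
$g\ge\pi(v^-)\ge x(B_v)+\frac34x(F_{v^-})$. As before, \eqref{eq:pi} gives
$g-\pi(v)\ge\frac14g-x(B_{v^+})-\frac34x_F$, and integrating over $u$ gives
\[
L\ge\frac{gh}4-\sum_{v\in V\setminus\{v_0\}}x(B_v)(h-0.8y_v)_+
-\frac34h\,x_F.
\]
Call the coefficient with which $x(\sigma)$ is subtracted here the
\emph{charge} of $\sigma$. By~\eqref{eq:bw}, $e(\sigma)$ is at least the charge
of $\sigma$, for every row.

We claim that $e(\sigma)$ exceeds the charge by at least $H-h$ for all rows
except $\start$, $F_{v_0}$ and $B_{v_0}$. There is nothing more to prove if
$h=H$, so suppose that $0.8y_v\le h<H$ for all vertices $v\ne v_0$. For $B_v$
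the claim follows from~\eqref{eq:bw}. The row $F_v$ earns at most $2h<0.74r$,
so $e(F_v)\ge H$. The rows $F_*$, $B_*$ and $\safe$ have no charge.

Each of the three exceptional rows pays the column player at least $0.75$ at
$v_0$, so their total probability is at most $\frac43g$. By~\eqref{eq:phi},
\[
\Phi\ge\frac{gh}4+(H-h)\Big(1-\frac43g\Big)+r(g-0.6).
\]
The right side is increasing in $g$, because $r>\frac43H$. Taking $g=0.6$, we
get $\Phi\ge0.15h+0.2(H-h)\ge0.15H>0.0211$, which is a contradiction.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
By Lemma~\ref{lem:backward}, two cases remain. If $0.15<r<\frac49$, then
Lemma~\ref{lem:row} gives $T\ge0.141(0.75-g)$. By~\eqref{eq:phi},
\[
\Phi\ge0.141(0.75-g)+0.141(g-0.6)=0.02115.
\]
If $r\le0.15$, then Lemma~\ref{lem:row} gives $g\ge0.75-4T$.
By~\eqref{eq:phi} and Lemma~\ref{lem:forward},
\begin{align*}
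\Phi&\ge0.15r+(1-4r)T\ge0.15r+(1-4r)\Big(\frac1{35}-0.178r\Big)\\
&\ge\frac1{35}-0.143r+0.712r^2\ge\frac1{35}-\frac{0.143^2}{4\cdot0.712}>0.0213.
\end{align*}
Both cases contradict $\Phi<0.0211$.
\end{proof}

\section{Hardness of finding an approximate equilibrium}
\label{sec:hard}

\paragraph{Overview.}
We now simulate $\pcal$ by a much smaller game $\gcal$, in which vertices are
replaced by messages of $\fcal$. Each profile of $\gcal$ will be decoded to a
profile of $\pcal$, with two properties.
\begin{itemize}
\item (\textbf{Completeness}) Each player can imitate a best response to the
decoded profile.
\item (\textbf{Soundness}) A $\frac1{100}$-NE of $\gcal$ decodes to a profile
whose regrets sum to less than $0.0211$.
\end{itemize}
Fix $k$, and let $J=10^6$, $\eta=1/J$ and $K=\eta^{-J}$. Take $\delta$ and
$\Lambda$ from Lemma~\ref{lem:decode}. These choices make the constants hidden
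in the size of $\gcal$ very large, and we do not try to optimize them.

\subsection{The construction}

A pure strategy of $\gcal$ has three parts.
\begin{itemize}
\item A \emph{kind}. This is one of $F$, $B$, $\start$ and $\safe$ for the row
player, and one of $\mathsf{in}$ and $\out$ for the column player.
\item A \emph{message}. The row player sends a message of \mone, whose question
we call $s$. The column player sends a message of \mtwo, whose question we call
$t$.
\item A sequence of $J$ \emph{traps}. The $i$th trap is a subset of $\Omega$ of
size at most $\eta^iN$.
\end{itemize}

\paragraph{Base payoffs.}
The kinds and messages determine a pair of \emph{base payoffs}, which is always
an entry of Table~\ref{tab:path}.
\begin{itemize}
\item Suppose that the kinds are $(F,\mathsf{in})$ or $(B,\mathsf{in})$, and
that Arthur accepts the messages, whose times are $\tau$ and $\tau'$. We use
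the entry for $F_v$ or $B_v$, respectively, against $v^-$, $v$ or $v^+$,
according to whether $\tau'-\tau$ is $-1$, $0$ or $1$. These entries do not
depend on $v$.
\item If the kinds are $(\start,\mathsf{in})$ and the message of the column
player is honest for $v_0$, then the base payoffs are $(0,1)$.
\item In all other cases, we use the row $F_*$, $B_*$, $\start$ or $\safe$,
according to the kind of the row player. We use the column $\out$ if the column
player has kind $\out$, and the column $*$ otherwise.
\end{itemize}

\paragraph{Payoffs.}
Draw two \emph{scales} $i,i'\in[J]$ uniformly and independently. The column
player is \emph{caught} if $t$ lies in the $i$th trap of the row player. The
row player is caught if $s$ lies in the $i'$th trap of the column player. Each
player receives
\[
\begin{cases}
0&\text{if that player is caught,}\\
1&\text{if only the opponent is caught,}\\
0.95\cdot(\text{the base payoff})&\text{if neither is caught.}
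\end{cases}
\]
The entries of $\gcal$ are the averages of these values over the two scales, so
they lie in $[0,1]$.

There are at most $2^{JN}$ sequences of traps. As in the DFS reduction, this is
where the small question sets are needed. Since $q=O(m^{1/(2k)})$, the number
of strategies, and the time needed to write down $\gcal$, are
\begin{equation}
\label{eq:size}
2^{O(qN\log N)}=2^{O(m^{1/2+1/(2k)}\log m)}.
\end{equation}

\paragraph{Decoding a profile.}
Fix a profile $(\xbf,\ybf)$ of $\gcal$. From now on, probabilities refer to the
independent choice of two pure strategies from this profile, and of the two
scales. For $0\le i\le J$, let $H_i$ be the set of questions to which $\ybf$
gives probability more than $1/(\eta^iN)$. These sets decrease with $i$, and
$|H_i|\le\eta^iN$. The column player is \emph{heavy} if $t\in H_i$, and
\emph{light} otherwise. We define these events for the row player in the same
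way, using $\xbf$, $s$ and $i'$. The events for the two players are
independent.

For each message, let $\mu$ be the probability that the row player sends it and
is light. Define $\nu$ in the same way for the column player. A question that
is light at some scale has probability at most $K/N$, so both measures are
$K$-spread. Let $\lcal$ be the list given by Lemma~\ref{lem:decode}.

A pure strategy of kind $F$, $B$ or $\mathsf{in}$, whose message decodes to
$v\in\lcal\cup\{*\}$, is decoded to the strategy $F_v$, $B_v$ or $v$ of
$\pcal$, respectively. The other kinds are decoded to the strategies of the
same name. Let $\bar\xbf$ and $\bar\ybf$ be the distributions of the decoded
strategies, each conditioned on that player being light. If a player is never
light, then we use $\safe$ or $\out$ instead. Let $f$ and $g$ be the best
response payoffs under $(\bar\xbf,\bar\ybf)$ in $\pcal$. The strategies $\safe$
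and $\out$ ensure that $f\ge0.32$ and $g\ge0.6$.

\subsection{Completeness}

Let $f^*$ and $g^*$ be the best response payoffs under $(\xbf,\ybf)$ in
$\gcal$. Define the random variable $\hat f$ to be $1$ if the column player is
heavy, and $0.95f$ otherwise. Define $\hat g$ to be $1$ if the row player is
heavy, and $0.95g$ otherwise.

\begin{lemma}
\label{lem:complete}
We have $f^*\ge\EE[\hat f]-\eta$ and $g^*\ge\EE[\hat g]-\eta$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a best response to $\bar\ybf$ in $\pcal$. The row player can
use the kind of $\sigma$, a uniformly random question, and the traps
$H_1,\dots,H_J$. If $\sigma$ is $F_v$ or $B_v$ with $v\in V$, then the message
is the honest one for $v$, and otherwise the answer is arbitrary.

A message that decodes to a vertex is honest for that vertex. So by
Lemma~\ref{lem:honest}, the base payoff of this deviation against any pure
strategy is at least the payoff of $\sigma$ against the decoded strategy. The
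deviation catches every heavy opponent. Hence it would earn at least
$\EE[\hat f]$ if it were never caught, and it is caught with probability at
most $\eta$.

The column player can deviate in the same way, sending the honest message for
$v$ if the best response is a vertex $v$. Against a strategy of kind $\start$,
the honest message for $v_0$ has base payoff $1$, as required.
\end{proof}

\subsection{Soundness}

The reason for having many scales is that traps then do almost nothing against
a light player.

\begin{lemma}
\label{lem:light}
For each player, the probability of being both light and caught is at most
$2\eta$.
\end{lemma}
\begin{proof}
By symmetry, we consider the column player. The sets $H_{i-1}\setminus H_i$ are
disjoint, so $\Pr[t\in H_{i-1}\setminus H_i]\le1/J=\eta$. Given $i$ and the
strategy of the row player, the questions of the $i$th trap that lie outside
$H_{i-1}$ have total probability at most $\eta^iN/(\eta^{i-1}N)=\eta$.
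\end{proof}

A heavy player may be able to fool Arthur, and so we have no control over the
base payoffs in that event. We deal with this by giving less weight to the
regret of a heavy player. Let $\omega$ be $\frac1{15}$ if the row player is
heavy, and $1$ otherwise. Define $\omega'$ in the same way for the column
player. Let $U$ and $U'$ be the random payoffs of the two players.

\begin{lemma}
\label{lem:weight}
The regret of the row player is at least $\EE[\omega(f^*-U)]-2\eta$, and the
regret of the column player is at least $\EE[\omega'(g^*-U')]-2\eta$.
\end{lemma}
\begin{proof}
By symmetry, we consider the row player, whose regret is $\EE[f^*-U]$. It
suffices to show that $\EE[\mathbf 1_{\mathrm{heavy}}(f^*-U)]\ge-2\eta$.

For a pure strategy $a$, let $U_0(a)$ be the expected payoff that $a$ would get
if the traps of the column player were empty. Let
$\lambda(a,i')=U_0(a)-\EE[U\mid a,i']$, and let $\bar\lambda(a)$ be its average
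over $i'$. Then $0\le\lambda(a,i')\le\Pr[\text{caught}\mid a,i']$. The payoff
of $a$ is $U_0(a)-\bar\lambda(a)\le f^*$, and so
$f^*-\EE[U\mid a,i']\ge\lambda(a,i')-\bar\lambda(a)$. Being heavy depends only
on $a$ and $i'$. Therefore, by Lemma~\ref{lem:light},
\[
\EE[\mathbf 1_{\mathrm{heavy}}(f^*-U)]
\ge\EE[\mathbf 1_{\mathrm{heavy}}\lambda]-\EE[\bar\lambda]
=-\EE[\mathbf 1_{\mathrm{light}}\lambda]\ge-2\eta.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:sound}
If $(\xbf,\ybf)$ is a $\frac1{100}$-NE of $\gcal$, then the regrets of
$(\bar\xbf,\bar\ybf)$ in $\pcal$ sum to less than $0.0211$.
\end{lemma}
\begin{proof}
Let $\tilde U$ and $\tilde U'$ be the payoffs that result if light players are
treated as not being caught, and define
\[
W=\omega(\hat f-\tilde U)+\omega'(\hat g-\tilde U').
\]
We first bound $\EE[W]$ from above. By Lemma~\ref{lem:weight}, we have
$\EE[\omega(f^*-U)+\omega'(g^*-U')]\le0.02+4\eta$. Since $\omega$ is
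independent of $\hat f$, and $\omega'$ is independent of $\hat g$,
Lemma~\ref{lem:complete} lets us replace $f^*$ and $g^*$ by $\hat f$ and
$\hat g$ at a cost of $2\eta$. By Lemma~\ref{lem:light}, the pairs $(U,U')$ and
$(\tilde U,\tilde U')$ differ with probability at most $4\eta$, which costs a
further $8\eta$. Hence
\begin{equation}
\label{eq:upper}
\EE[W]\le0.02+14\eta.
\end{equation}

Now suppose that the regrets in $\pcal$ sum to at least $0.0211$. We bound
$\EE[W]$ from below by considering four events. Note that every entry of
Table~\ref{tab:path} has one payoff that is at most $0.75$.
\begin{itemize}
\item \emph{Both players are light.} Conditioned on this event, the decoded
strategies have distribution $\bar\xbf\times\bar\ybf$. The base payoffs are at
most the payoffs of the decoded strategies, unless the messages are
unexplained. For the kind $\start$, this uses the fact that $v_0$ comes first
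in $\lcal$. By Lemma~\ref{lem:decode}, if this event has probability $P$, then
it contributes at least
\[
0.95\cdot0.0211\cdot P-2\eta=0.020045\,P-2\eta.
\]
\item \emph{Only the row player is heavy.} If the row player is caught, then
$\frac1{15}\tilde U+\tilde U'=1$. Otherwise this sum is at most
$0.95(1+\frac{0.75}{15})<1$. Since $\hat g=1$, we have
$W\ge\frac{0.95\cdot0.32}{15}>0.0202$.
\item \emph{Only the column player is heavy.} In the same way,
$W\ge\frac{0.95\cdot0.6}{15}=0.038$.
\item \emph{Both players are heavy.} We have
$\tilde U+\tilde U'\le0.95\cdot1.75$, whether or not anyone is caught. So
$W\ge\frac{2-0.95\cdot1.75}{15}=0.0225$.
\end{itemize}
Thus $\EE[W]\ge0.020045-2\eta$. Since $16\eta=0.000016$, this
contradicts~\eqref{eq:upper}.
\end{proof}

\subsection{The result}

Putting the three parts together gives our reduction.

\begin{theorem}
\label{thm:main}
Fix $\gamma>0$. Given an \EOL{} instance of size $m$, we can construct a
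bimatrix game with payoffs in $[0,1]$, in deterministic time
$2^{O(m^{1/2+\gamma})}$, with the following property. From any
$\frac1{100}$-NE of the game, a solution of the instance can be computed in
time polynomial in the encoding lengths of the game and the equilibrium.
\end{theorem}
\begin{proof}
Take $k\ge1/\gamma$ and construct $\gcal$. The time bound follows
from~\eqref{eq:size}. Given a $\frac1{100}$-NE, compute the list $\lcal$ as
above. Since $\gcal$ has $2^{\Omega(N)}$ strategies, Lemma~\ref{lem:decode}
shows that this takes polynomial time.

All vertices in the support of $\bar\ybf$ lie in $\lcal$. We have
$|\lcal|\le\Lambda<M$ for large $m$, so this support contains no entire cycle.
By Lemmas~\ref{lem:sound} and~\ref{lem:path}, it must contain a sink, or a
source other than $v_0$. We find such a vertex by testing each member of
$\lcal$, and Lemma~\ref{lem:local} turns it into a solution.
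\end{proof}

\begin{theorem}
\label{thm:lower}
If PETH holds, then there is no constant $c>0$ for which a $\frac1{100}$-NE of
an $n\times n$ bimatrix game with payoffs in $[0,1]$ can be found in
$n^{O(\log^{1-c}n)}$ time.
\end{theorem}
\begin{proof}
Suppose that there is such an algorithm, where we may assume that $c<1$. Apply
Theorem~\ref{thm:main} with $\gamma=c/4$. This solves \EOL{} in time
\[
2^{O(m^{(1/2+c/4)(2-c)})}=2^{O(m^{1-c^2/4})},
\]
which contradicts PETH.
\end{proof}

\end{document}
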